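\documentclass[a4paper,11pt,leqno]{article}
\usepackage{amsmath,amssymb,amsthm}

\title{Divisorial contractions to regular threefold points\\ in arbitrary characteristic}
\author{Claude}
\date{Autonomous unpublished manuscript}

\theoremstyle{definition}
\newtheorem{Definition}{Definition}[section]
\newtheorem{Text}[Definition]{}
\theoremstyle{plain}
\newtheorem{Theorem}[Definition]{Theorem}
\newtheorem{Proposition}[Definition]{Proposition}
\newtheorem{Lemma}[Definition]{Lemma}
\newtheorem{Corollary}[Definition]{Corollary}
\numberwithin{equation}{Definition}

\newcommand{\bC}{\mathbb C}
\newcommand{\bP}{\mathbb P}
\newcommand{\bQ}{\mathbb Q}
\newcommand{\bZ}{\mathbb Z}
\newcommand{\cO}{\mathcal O}
\newcommand{\cR}{\mathcal R}
\newcommand{\fa}{\mathfrak a}
\newcommand{\fb}{\mathfrak b}
\newcommand{\fm}{\mathfrak m}
\DeclareMathOperator{\ord}{ord}
\DeclareMathOperator{\ini}{in}
\DeclareMathOperator{\Spec}{Spec}
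\DeclareMathOperator{\Proj}{Proj}

\begin{document}
\maketitle

\begin{abstract}
We prove that every terminal divisorial contraction to a regular point of a three dimensional excellent scheme is a weighted blowup with weights $(1,a,b)$. The characteristic may be positive or mixed, and the residue field is arbitrary. The same holds for contractions which are extremal only with respect to a finite group. We also classify the contractions to terminal quotient points, ordinary double points and ordinary c$A_n$ points in every characteristic, and show that the set of canonical thresholds at a regular point does not depend on the local ring.
\end{abstract}

\section{Introduction}
The purpose of this paper is to carry the explicit study of three dimensional divisorial contractions beyond the complex numbers.

Over $\bC$, Kawamata \cite{Km96} determined the contractions to terminal quotient points, and Corti \cite{Co00} those to ordinary double points. Corti conjectured that a contraction to a smooth point is a weighted blowup, and Kawakita proved this \cite{Ka01}. Kawakita then treated c$A_n$ points and proved Reid's general elephant conjecture for contractions to Gorenstein points \cite{Ka02}\cite{Ka03}. Further singularities are treated in \cite{Ha99}, \cite{Ka05} and \cite{Ya18}. These results are the local input of the Sarkisov program.

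The minimal model program for threefolds is now available in positive and mixed characteristic, at least for residue characteristics greater than five \cite{HX15}\cite{B+23}. It is also much used over nonclosed fields and with group actions. Kawakita's arguments do not reach these settings. They rest on the classification of terminal singularities, the singular Riemann-Roch formula and the Kawamata-Viehweg vanishing theorem, and they assume a geometrically irreducible exceptional divisor. In small characteristic the vanishing theorem fails, and a terminal threefold need not even be Cohen-Macaulay \cite{To19}. We show that Corti's conjecture nevertheless holds without any restriction.

\begin{Theorem}\label{thm:main}
Let $R$ be an excellent regular local ring of dimension three, and let $f\colon Y\to X=\Spec R$ be a divisorial contraction to the closed point. Then $f$ is the weighted blowup with weights $(1,a,b)$ in a regular system of parameters, where $a$ and $b$ are coprime. Conversely every such blowup is a divisorial contraction.
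\end{Theorem}

In particular $Y$ has only cyclic quotient singularities, and $|-K_Y|$ has a member with only Du Val singularities of type $A$. Localising, we see that in any dimension a divisorial contraction whose centre has codimension three and meets the regular locus is generically such a blowup. Over $\bC$, Boissi\`ere and Floris \cite{BF21} described these contractions when the centre is a $G$-simply connected orbit of a connected group $G$. The generality of the residue field also yields the equivariant theorem.

\begin{Theorem}\label{thm:G}
Let $G$ be a finite group. The exceptional divisor of a $G$-divisorial contraction to a regular point is irreducible, so the contraction is as in \textup{(\ref{thm:main})}.
\end{Theorem}

For singular centres we obtain the following. Over $\bC$, the third part is due to Corti and Mella \cite{CM04} when $d=3$ and is contained in \cite{Ka03} in general. We do not obtain a classification over arbitrary compound Du Val points in positive characteristic.

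\begin{Theorem}\label{thm:sing}
The following hold in every characteristic.
\begin{enumerate}
\item The only $G$-divisorial contraction to a quotient point of type $\frac1r(1,\alpha,r-\alpha)$ is the weighted blowup with these weights.
\item The only $G$-divisorial contraction to an ordinary double point is the blowup of the point.
\item Let $X=\Spec\Bbbk[[x,y,z,t]]/(xy-g(z,t))$, where $\Bbbk$ is algebraically closed and the initial form of $g$ is a product of $d\ge2$ pairwise nonproportional linear forms. Every divisorial contraction to the closed point is a weighted blowup with weights $(d-i,i,1,1)$, $0<i<d$.
\end{enumerate}
\end{Theorem}

The \emph{canonical threshold} at the closed point of a nonzero proper ideal $\fa\subset R$ is the infimum of $k_v/v(\fa)$. Here $v$ runs over the prime divisors centred at that point, and $k_v$ is the discrepancy. Stepanov \cite{St11} deduced the ascending chain condition over $\bC$ from \cite{Ka01}.

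\begin{Theorem}\label{thm:ct}
The set of these thresholds is the same for all rings $R$ as in \textup{(\ref{thm:main})}. It consists of the thresholds of monomial ideals, and it satisfies the ascending chain condition.
\end{Theorem}

Our proof never examines the singularities of $Y$. We prove instead, by induction on the discrepancy, that weighted blowups maximise $v(\fa)/k_v$. We pass to the best weighted blowup. A better divisor would give a second weighted blowup at a regular point of the first, and the work lies in controlling their relative position. Comparison of discrepancies goes back to \cite{Km96}, and restriction of a pair to the exceptional divisor to \cite{Co00}. We combine them with an estimate (\ref{lem:two}) which compares a monomial valuation with the leading form along a curve, in the spirit of Okounkov's flag valuations.

Section \ref{sec:prel} formulates the main inequality, and Section \ref{sec:basic} collects the basic estimates. Section \ref{sec:red} reduces the inequality to a local problem, which is solved in Sections \ref{sec:one} and \ref{sec:two}. Section \ref{sec:appl} contains the remaining applications.

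\section{Preliminaries and statements}\label{sec:prel}
All schemes are excellent and have dualising complexes. We identify a prime divisor over $X$ with its valuation $v$, and write $k_v=k_{v/X}$ for its discrepancy. A normal scheme $Y$ is \emph{terminal} if $K_Y$ is $\bQ$-Cartier and $k_{v/Y}>0$ for every exceptional $v$. A germ $P\in X$ is the spectrum of a three dimensional local ring. Its residue field is denoted by $\Bbbk$.

\begin{Definition}
Let $f\colon Y\to X\ni P$ be a projective birational morphism of terminal schemes with $-K_Y$ ample. It is a \emph{divisorial contraction to $P$} if its exceptional locus is a prime divisor $E$ with $f(E)=P$. It is a \emph{$G$-divisorial contraction to $P$} if it is equivariant for a finite group $G$, possibly trivial, and its exceptional locus is a divisor $E$ over $P$ whose components form one orbit.
\end{Definition}

\begin{Text}\label{txt:mono}
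By \emph{parameters} of a regular local ring $\cO$ we mean a regular system of parameters. Parameters $z_i$ and positive weights $\omega_i$ define a \emph{monomial valuation} $v$. Its valuation ideals are generated by monomials, and its graded ring is the polynomial ring in the initial forms $\ini_vz_i$. We use three standard facts.
\begin{enumerate}
\item A valuation $v'$ with $v'\ge0$ on $\cO$ and $v'(z_i)\ge\omega_i$ satisfies $v'\ge v$ on $\cO$.
\item $v$ is monomial in any parameters whose initial forms generate its graded ring.
\item Every element is a finite sum of distinct monomials with unit coefficients. Its value is the least weight of these monomials.
\end{enumerate}
In dimension three we call $v$ \emph{elementary} if its weights are $(1,s,s')$ with positive integers $s,s'$, not necessarily coprime. Then $k_v=s+s'$.
\end{Text}

\begin{Theorem}\label{thm:ineq}
Let $P\in X=\Spec R$ be a regular germ, $\fa$ a nonzero ideal and $v$ a prime divisor centred at $P$. Then there is an elementary valuation $w$ with weights $(1,a,b)$, $a$ and $b$ coprime, such that $v(\fa)/k_v\le w(\fa)/k_w$.
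\end{Theorem}

\begin{Definition}
Let $0<\alpha<r$ be coprime. We call $P$ a \emph{quotient point} of type $\frac1r(1,\alpha,r-\alpha)$ if $\cO_{X,P}$ is the degree zero part of a $\bZ/(r)$-graded regular local ring which has residue field $\Bbbk$ and homogeneous parameters of degrees $1,\alpha,r-\alpha$. In this case $v_P$ denotes the valuation with weights $\frac1r(1,\alpha,r-\alpha)$.

We call $P$ an \emph{ordinary double point} if its tangent cone is the cone over a smooth quadric surface. In this case $v_P$ denotes the order at $P$.
\end{Definition}

\begin{Theorem}\label{thm:dom}
Let $P$ be a quotient point or an ordinary double point. Then $v(\fa)/k_v\le v_P(\fa)/k_{v_P}$ for every nonzero ideal $\fa$ and every prime divisor $v$ centred at $P$.
\end{Theorem}

\begin{Text}\label{txt:deduce}
These inequalities classify contractions as follows. Let $f$ be a $G$-divisorial contraction, with $K_Y=f^*K_X+k_EE$. For sufficiently divisible $N$, the ideal $\fa=f_*\cO_Y(-Nk_EE)$ generates $\cO_Y(-Nk_EE)$. Hence
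\begin{equation}\label{eqn:unique}
v(\fa)=N(k_v-k_{v/Y})\le Nk_v
\end{equation}
for every $v$ centred at $P$, with equality exactly for the components of $E$. Therefore the valuation $w$ of (\ref{thm:ineq}), or $v_P$ in (\ref{thm:dom}), is a component of $E$.

When $E$ is prime it determines $Y=\Proj\bigoplus_i f_*\cO_Y(-iE)$. This gives the first assertion of (\ref{thm:main}). The property (\ref{thm:dom}) characterises $v_P$, so $v_P$ is $G$-invariant, and the first two parts of (\ref{thm:sing}) follow.

The weighted blowup with weights $(1,a,b)$ in $x_0,x_1,x_2$ has only quotient points as singularities (\ref{txt:quot}), and these are terminal (\ref{txt:kawamata}). This gives the converse in (\ref{thm:main}). The strict transform of $x_1x_2=x_0^{a+b}$ is an anticanonical divisor with singularities $A_{a-1}$ and $A_{b-1}$.
\end{Text}

\section{Basic numerical estimates}\label{sec:basic}
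\begin{Lemma}\label{lem:order}
Let $\fb$ be an ideal of order at most $N$ in a regular local ring of dimension at least two. Then $v(\fb)\le Nk_v$ for every prime divisor $v$ centred at the closed point.
\end{Lemma}

\begin{proof}
The blowup of the closed point has discrepancy at least one, and the weak transform of $\fb$ has order at most $N$ everywhere. Use induction on $k_v$.
\end{proof}

\begin{Text}\label{txt:contact}
Let $v$ be monomial with weights $(\omega_0,\omega_1,\omega_2)$ in $z_0,z_1,z_2$. Let $\Gamma\subset(z_0=0)$ be a regular curve on which $z_1$ is a uniformiser. With $n=\ord(z_2|_\Gamma)\in[1,\infty]$, set
\[
\kappa=\min\{n\omega_1,\omega_2\},\qquad r=\max\{\omega_1,\omega_2/n\}.
\]
Both numbers lie between $\omega_1$ and $\omega_2$, and
\[
\kappa r=\omega_1\omega_2,\qquad \kappa+r\le\omega_1+\omega_2 .
\]
Let $\bar v$ be the monomial valuation with weights $(\omega_1,\omega_2)$ on $z_0=0$. Then $\kappa=\bar v(\Gamma)$, and $\bar v(\varphi|_{z_0=0})\ge v(\varphi)$.

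Let the ideal of $\Gamma$ be $(z_0,\gamma)$ with $v(\gamma)\ge\kappa$. For instance we may take $\gamma=z_2-\varepsilon z_1^n$ with a unit $\varepsilon$, or $\gamma=z_2$ if $n=\infty$. Any choice of positive weights for $z_0$ and $\gamma$ attaches to a nonzero $\varphi$ its \emph{leading form} $\sum g_{lm}z_0^l\gamma^m$ along $\Gamma$, with $g_{lm}\in\cO_\Gamma$.
\end{Text}

\begin{Lemma}\label{lem:two}
If $g_{lm}\ne0$ has order $p$, then $v(\varphi)\le l\omega_0+m\kappa+pr$. Similarly, let $C=\nu\Gamma+C'$ be an effective $\bQ$-divisor on $z_0=0$ such that $C'|_\Gamma$ has finite order $p$. Then $\bar v(C)\le\nu\kappa+pr$.
\end{Lemma}

\begin{proof}
Let $M$ run over the monomials $z_1^i$ if $\kappa=\omega_2$, and over the monomials $z_1^iz_2^j$ with $i<n$ otherwise. In the first case $\ini_v\gamma$ contains the term $z_2$. In the second it is a nonzero scalar multiple of $z_1^n$ modulo $z_0$. In both cases the initial forms of the elements $z_0^l\gamma^mM$ form a basis of the graded ring of $v$.

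Thus, in the completion, $\varphi$ is a sum of such elements with unit coefficients, each of value at least $v(\varphi)$. The monomials $M$ have distinct orders on $\Gamma$, so terms with the same $(l,m)$ do not cancel there. Hence a term $z_0^l\gamma^mM$ with $\ord(M|_\Gamma)=p$ occurs, and $v(M)\le pr$. The second assertion has the same proof without $z_0$.
\end{proof}

\begin{Corollary}\label{cor:crit}
Let $\varphi$ have multiplicity at most $N$ along a regular curve $\Gamma$. Assume that a coefficient of its leading form, for equal weights, has order at most $N$. Then $w(\varphi)\le Nk_w$ for every elementary $w$.
\end{Corollary}

\begin{proof}
The assumption does not depend on the generators of the ideal of $\Gamma$. Raise the weights $(1,s,s')$ of $w$, where $s\le s'$, to $(s,s,s')$. Let $z_1$ be one of the three parameters which is a uniformiser on $\Gamma$. From another parameter, of weight $s$, subtract a multiple of $z_1$ to obtain a parameter $z_0$ vanishing on $\Gamma$. Then $\omega_0=s\le\kappa$, and (\ref{lem:two}) gives the bound $N(\kappa+r)\le N(s+s')$.
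\end{proof}

\begin{Text}\label{txt:cases}
Let $w$ be elementary with $k=k_w$, and let $t\in\fm\setminus\fm^2$. We construct a monomial valuation $v$ with weights $(1,\sigma,\sigma')$, $\sigma\le\sigma'$, whose first parameter is $t$, and a number $T\ge\sigma+\sigma'$ with $v\ge(T/k)w$.
\begin{enumerate}
\item (transversal case) If $w(t)=1$, then $w$ has weights $(1,s,s')$, $s\le s'$, in parameters $t,\xi,\eta$. Take $v=w$ and $T=k$.
\item (tangential case) Let $w(t)\ge2$. Write the parameters of $w$ as $\tau,\xi,\eta$ with weights $(1,s,s')$, where $\xi$ has the least weight among those occurring linearly in $t$. Then $s\ge2$ and $t,\tau,\eta$ are parameters. Moreover $\xi\in(t,\tau^2,\eta)$, and $\xi\in(t)+\fm^2$ if $s'<s$. Put $\rho=s'/s$ and $T=1+\rho$. Give $t,\tau,\eta$ the weights $(1,1/2,\max\{1/2,\rho\})$. Then $v\ge w/s$.
\end{enumerate}
\end{Text}

\begin{Text}\label{txt:kawamata}
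We prove (\ref{thm:dom}) for quotient points by induction on $r$. Put $\beta=r-\alpha$. The germ is log regular, so the usual toric formulae apply \cite{Kt94}. The weighted blowup $Z\to X$ has exceptional divisor $F=\bP(1,\alpha,\beta)$ with discrepancy $1/r$. It is regular outside quotient points of types $\frac1\alpha(1,\beta,-\beta)$ and $\frac1\beta(1,\alpha,-\alpha)$. In particular quotient points are terminal.

Replacing $\fa$ by a power, we assume that $N=rv_P(\fa)$ is divisible by $r\alpha\beta$. Write $\fa\cO_Z=\fb\cO_Z(-(N/r)F)$. We must show $v(\fb)\le Nk_{v/Z}$. The restriction of $\fb$ to $F$ contains a nonzero form of weighted degree $N$. Its ordinary degree is at most $N$. So $\fb$ has order at most $N$ away from the quotient points, and (\ref{lem:order}) applies there.

Let $Q$ be the point of index $\alpha\ge2$. A monomial $z_1^iz_2^jz_3^l$ of the form shows that $\alpha v_Q(\fb)\le i+\beta l\le N$. Hence the induction applies at $Q$. The other point is symmetric. \qed
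\end{Text}

\section{Reduction to a regular point of a weighted blowup}\label{sec:red}
\begin{Text}\label{txt:setup}
Suppose that (\ref{thm:ineq}) fails. Choose a counterexample $(R,\fa,v_0)$ with $k_{v_0}$ least. Adding a high power of $\fm$, we assume that $\fa$ is $\fm$-primary. Then $w(\fa)$ is bounded on elementary valuations, so $w(\fa)/k_w$ attains its maximum at one of them, say $B$.

Let $B$ have weights $(1,a,b)$, $a\le b$, in $x_0,x_1,x_2$. Dividing $a$ and $b$ by a common factor does not decrease the ratio, so we take them coprime. Replacing $\fa$ by a power, we have $B(\fa)=N(a+b)$ with $ab\mid N$. Thus
\begin{equation}\label{eqn:max}
w(\fa)\le Nk_w\quad\text{for every elementary valuation $w$ of $R$.}
\end{equation}
Until the end of Section \ref{sec:two}, $Y\to X$ is the weighted blowup defined by $B$, and $E=\bP(1,a,b)$ is its exceptional divisor. Write $\fa\cO_Y=\fb\cO_Y(-N(a+b)E)$. Then $v(\fa)-Nk_v=v(\fb)-Nk_{v/Y}$ for all $v$. In particular $v_0(\fb)>Nk_{v_0/Y}$.
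\end{Text}

\begin{Text}\label{txt:rees}
The extended Rees algebra of $B$ is
\[
\cR=R[U,X_0,X_1,X_2]/(x_0-UX_0,\ x_1-U^aX_1,\ x_2-U^bX_2).
\]
Its variables have degrees $-1,1,a,b$, and $\cR/(U)=\Bbbk[X_0,X_1,X_2]$. For $\varphi\in\fa$, the element $\varphi^\flat=\varphi/U^{N(a+b)}$ of $\cR$ has degree $N(a+b)$. These elements generate $\fb$.

\emph{From now on all values, orders, degrees and exponents attached to $\fb$, to $\varphi^\flat$, or to its initial and leading forms and their factors, are divided by $N$.}

On the chart $X_0=1$ we use $t=x_0$, $x=x_1/t^a$ and $y=x_2/t^b$. Expand $\varphi$ in $x_0,x_1,x_2$. Then $\varphi^\flat$ is a sum of monomials $t^lx^my^p$, with coefficients in $R^\times$, such that
\begin{equation}\label{eqn:deg}
am+bp-l\le a+b .
\end{equation}
\end{Text}

\begin{Text}\label{txt:quot}
$Y$ is regular outside the points $Q_a=(0:1:0)$ and $Q_b=(0:0:1)$, which are singular when $a\ge2$ and $b\ge2$ respectively. If $b\ge2$, define coprime integers $a',b'$ by
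\[
a'b-ab'=1,\qquad 1\le a'\le b'<b .
\]
Note that $b'=1$ means $b=a+1$.

The point $Q_b$ is a quotient point of type $\frac1b(1,b-b',b')$ with parameters $X_1,X_0,U$. The valuation $v_{Q_b}$ is the elementary valuation of $R$ with weights $(1,a',b')$. So (\ref{eqn:max}) says that \emph{some $\varphi^\flat$ has weight at most $1$ when $X_1,X_0,U$ have weights $1,b-b',b'$.} The corresponding statement holds at $Q_a$. By (\ref{txt:kawamata}), the centre of $v_0$ is not a quotient point.
\end{Text}

\begin{Text}\label{txt:curves}
Let $\Gamma\subset E$ be an integral curve, defined by a form $G$ of degree $d$. If $d<a+b$, then $G$ is at most linear in $X_2$, so $\Gamma$ is of one of the following types.
\begin{enumerate}
\item (type V) $a<b$ and $G\in\Bbbk[X_0,X_1]$.
\item (type S1) $d=b$, and $G=X_2$ after a change of parameters. This includes all lines when $a=b=1$.
\item (type S2) $d=b+c$ is a multiple of $a$, $0<c<a$, and $G=X_0^cX_2-h(X_0,X_1)$.
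\end{enumerate}
These curves are regular on the chart $X_0=1$. Types V and S2 pass through $Q_b$, and type S1 through $Q_a$.

For any $\Gamma$, lift $G$ to $\cR$ by lifting its nonzero coefficients. For an integer $\lambda\ge1$, filter $\cR$ by giving $U,G$ the weights $\lambda,1$. Since $U,G$ is a regular sequence, the graded ring is a polynomial ring in two variables over the domain $\Bbbk[X_0,X_1,X_2]/(G)$. Let $\mu_\lambda$ be the least order of an element $\varphi^\flat$. Thus $\mu_1$ is the multiplicity of $\fb$ along $\Gamma$, and $\mu_\lambda\le\lambda\mu_1$.
\end{Text}

\begin{Lemma}\label{lem:mult}
We have $\mu_1\le1$. If $b\ge2$ and $Q_b\in\Gamma$, then $\mu_{b'}\le1$.
\end{Lemma}

\begin{proof}
For curves through a quotient point, both assertions follow from (\ref{txt:quot}). If $\mu_1>1$, then $d<a+b$, because some $\varphi^\flat$ restricts to a nonzero form on $E$. So only type S1 with $a=1$ remains. There the order along $\Gamma$ is the elementary valuation with weights $(1,1,b+1)$, and (\ref{eqn:max}) applies.
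\end{proof}

By (\ref{lem:order}), the centre of $v_0$ is a regular closed point $q\in Y$. Since $k_{v_0/Y}<k_{v_0}$, the theorem holds for $v_0$ over $\cO_{Y,q}$. \emph{We fix an elementary valuation $w$ of $\cO_{Y,q}$ with $w(\fb)>k$, where $k=k_{w/Y}=s+s'$.} Put $e=[\Bbbk(q):\Bbbk]$.

\begin{Lemma}\label{lem:flag}
Let $\Gamma$ be regular at $q$ with ideal $(t,\gamma)$, where $t$ is a local equation of $E$. Then the leading form of some $\varphi^\flat$ for the weights $(\lambda,1)$ has a term $gt^l\gamma^m$ with
\[
\lambda l+m=\mu_\lambda,\qquad p=\ord_qg\le\frac{(a+b+l-md)d}{abe}.
\]
\end{Lemma}

\begin{proof}
Take $\varphi^\flat$ of order $\mu_\lambda$. The coefficient of $U^lG^m$ in its leading form is a form on $\Gamma$ of degree $a+b+l-md$. If it is nonzero, B\'ezout's theorem gives the bound. Locally $\gamma$ is a unit multiple of $G$ modulo $t$. So the nonzero coefficient with least $l$ changes only by a unit when we pass to $(t,\gamma)$.
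\end{proof}

\begin{Text}
We may assume that $q$ lies in the chart $X_0=1$. If $a=1$, it suffices to permute the parameters of weight one. If $a\ge2$ and $q$ lies on $\ell=(X_0=0)$, then (\ref{lem:flag}) with $\Gamma=\ell$ and $\lambda=1$ gives $p\le(a+b+1)/ab\le1$. This contradicts (\ref{cor:crit}).

Take $v$, $\sigma$, $\sigma'$ and $T$ as in (\ref{txt:cases}), so that $v(\fb)>T\ge\sigma+\sigma'$. Choose $\varphi^\flat$ not vanishing on $E$, and let $C$ be its divisor on $E$ divided by $N$. Then $C$ has degree $a+b$ and $\bar v(C)>T$.
\end{Text}

\begin{Lemma}\label{lem:curve}
There is a curve $\Gamma\ni q$ of degree $d<a+b$ whose coefficient $\nu$ in $C=\nu\Gamma+C'$ exceeds $1$.
\end{Lemma}

\begin{proof}
Some component $\Gamma$ of $C$, of degree $d$, satisfies
\begin{equation}\label{eqn:ratio}
\kappa=\bar v(\Gamma)>\theta(\sigma+\sigma'),\qquad\text{where }\theta=d/(a+b).
\end{equation}
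We first find a curve with this property and $\theta<1$. Let $E'\to E$ be the weighted blowup defined by $\bar v$. Let $F$ be its exceptional curve and $\Gamma'$ the strict transform of $\Gamma$. Then
\[
(K_{E'}+F+\ell+\Gamma')\cdot\Gamma'=\frac{d(d-a-b)}{ab}-\frac{e\kappa(\kappa-\sigma-\sigma')}{\sigma\sigma'}.
\]
The left side is the degree of the canonical divisor plus the different on the normalisation of $\Gamma'$. The different is effective. By inversion of adjunction for excellent surfaces \cite[Theorem 5.1]{Ta18}, it has a coefficient at least one above every point where the pair is not purely log terminal. This applies to the points of $\Gamma'\cap F$ and of $\Gamma'\cap\ell$, which are disjoint nonempty sets. Hence the left side is nonnegative.

Suppose $\theta\ge1$. It follows that $\theta>1$ and
\[
(a+b)^2/ab>e(\sigma+\sigma')^2/\sigma\sigma'.
\]
Then $\sigma'/\sigma<b/a$, so $(a+b)/b<(\sigma+\sigma')/\sigma'$. Therefore $(a+b)/a>e(\sigma+\sigma')/\sigma$. The curve defined by the minimal polynomial of $x(q)$ has degree at most $ea$ and value at least $\sigma$. It satisfies (\ref{eqn:ratio}) with $\theta<1$.

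Let now $\Gamma$ be any curve satisfying (\ref{eqn:ratio}) with $\theta<1$. In each type of (\ref{txt:curves}) we have
\begin{equation}\label{eqn:small}
d(a+b-d)\le abe ,
\end{equation}
since either $d\ge b$ or $a\le d\le ea$. The order $p_0$ of $C'|_\Gamma$ at $q$ is at most $(a+b-\nu d)d/abe$. By (\ref{lem:two}),
\[
\sigma+\sigma'<\nu\kappa+r(a+b-\nu d)d/abe .
\]
At $\nu=1$ the right side is at most $\kappa+r\le\sigma+\sigma'$. At $\nu=0$ it is also at most $\sigma+\sigma'$, because $r<(1-\theta)(\sigma+\sigma')$. Hence $\nu>1$.
\end{proof}

\begin{Text}\label{txt:AB}
We fix this $\Gamma$ and record two inequalities. By (\ref{eqn:small}), the point $(\nu,p_0)$ lies on or below the segment from $(1,1)$ to $((a+b)/d,0)$. So for any positive numbers $\alpha,\beta,T'$,
\begin{equation}\label{eqn:segment}
\nu\alpha+p_0\beta>T'\ge\alpha+\beta\quad\text{implies}\quad\alpha(a+b)>T'd .
\end{equation}
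Let $\kappa,r$ be the numbers (\ref{txt:contact}) for $v$ and $\Gamma$. We obtain
\begin{equation}\tag{A}
\kappa(a+b)>Td .
\end{equation}

Next take $\lambda=1$, or take $\lambda=b'$ in types V and S2. By (\ref{lem:two}), (\ref{lem:mult}) and (\ref{lem:flag}), the affine function
\[
l+m\kappa+r(a+b+l-md)d/abe
\]
exceeds $T$ somewhere on the triangle $l,m\ge0$, $\lambda l+m\le1$. At $(0,1)$ it is at most $\kappa+r\le T$, and it increases with $l$. Therefore
\begin{equation}\tag{B}
l+\frac{r(a+b+l)d}{abe}>T\qquad\text{for }l=1/\lambda .
\end{equation}

In type V we have $d=ea$. Indeed $d/a$ divides $e$. If $d\le ea/2$, then (\ref{lem:flag}) with $\lambda=1$ gives $p\le(a+b+1)/2b\le1$, contrary to (\ref{cor:crit}). Since $(a+b)b'+1=(a'+b')b$, inequality (B) with $\lambda=b'$ becomes
\begin{equation}\tag{B$'$}
1+r(a'+b')>b'T .
\end{equation}

With $\Gamma$ unchanged, (A), (B) and (B$'$) hold for \emph{every} monomial valuation $v$ with weights $(1,\sigma,\sigma')$ and first parameter $t$ such that $v(\fb)>T\ge\sigma+\sigma'$. When $e=1$ we change $x_1,x_2$ so that $q$ is the origin $t=x=y=0$.
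\end{Text}

\section{Local analysis in the transversal case}\label{sec:one}
In this section we exclude $w(t)=1$. Here $v=w$ has weights $(1,s,s')$ in $t,\xi,\eta$, with $s\le s'$ and $T=k$.

\begin{Text}\label{txt:compose}
Assume that $e=1$ and that $t,x,\eta$ are parameters. Subtract from $x_1$ a polynomial in $t$ divisible by $t^{a+1}$. We can then take
\[
\xi=x,\qquad \eta=y-\sum_{i+js<s'}c_{ij}t^ix^j ,
\]
where each $c_{ij}$ is zero or a unit of $R$. A term with $ja\le b+i$ is removed by subtracting $c_{ij}x_0^{b+i-ja}x_1^j$ from $x_2$. This does not change $B$.

If all terms can be removed, then $w$ is the elementary valuation of $R$ with weights $(1,a+s,b+s')$, contrary to (\ref{eqn:max}). So some term has $ja\ge b+1$, and
\begin{equation}\label{eqn:bad}
(s'-1)a\ge s(b+1).
\end{equation}
\end{Text}

\begin{Lemma}
$\Gamma$ is not of type V.
\end{Lemma}

\begin{proof}
If $\kappa>s$, then $s<s'$ and $r\le\max\{s,s'/2\}\le(k-1)/2$. This contradicts (B$'$). So $\kappa=s$ and $r=s'$, and (A) reads $s'/s<(a+b)/ea-1$.

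Suppose $e\ge2$. Then $s'/s<(b-a)/2a$, so $b>3a$. By (B$'$),
\[
b's<1+a's'<1+s(b'-a'+1/a)/2 .
\]
Thus $a'+b'<3$ and $b=a+1$, a contradiction.

Hence $e=1$, $\Gamma=(t=x=0)$ and $s'/s<b/a$. As $\kappa=s$, the functions $t,x,\eta$ are parameters, after exchanging $\xi$ and $\eta$ if necessary when $s=s'$. This contradicts (\ref{eqn:bad}).
\end{proof}

\begin{Text}
Thus $d\ge b$, and (A) gives $\kappa>k/2$. Hence $s<s'$, $k\ge3$, and $n=\ord(\eta|_\Gamma)\ge2$.

We also have $e=1$. Otherwise (B), (A) and $r\le k-\kappa$ give
\[
k<1+\frac{k(a+b+1)}{2(a+b)} .
\]
This forces $k=3$ and $a=b=1$. Then $r=1$ and (B) reads $1+3/e>3$, which is false.
\end{Text}

\begin{Lemma}
$\Gamma$ is not of type S2.
\end{Lemma}

\begin{proof}
Write $d=ma=b+c$, where $m\ge2$. Put $\Delta=\kappa-mr$ and $l=1/b'$. From (A) with $k\ge\kappa+r$, and from (B), we get
\[
\Delta>\frac{rmc}{a-c},\qquad (k-\kappa-r)+\Delta<l+\frac{r(c+lm)}{b}.
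\]
If $b'=1$, then $m=2$ and $c=a-1$. So $2r<\Delta<1+r$, although $r\ge1$.

Let $b'\ge2$. Since $b>m(a-c)$ and $2c+m\le m^2c$, we have $r(c+lm)/b<\Delta/2$. Hence $2(k-\kappa-r)+\Delta<1$. But if $\kappa=s'$, then $\Delta=s'-ms$ is a positive integer. If $\kappa=ns<s'$, then $k-\kappa-r=(1-1/n)(s'-ns)\ge1/2$. Both cases are impossible.
\end{proof}

\begin{Lemma}
$\Gamma$ is not of type S1.
\end{Lemma}

\begin{proof}
Let $\Gamma=(t=y=0)$. Since $n\ge2$, (\ref{txt:compose}) applies. If $\kappa=s'$, then $r=s$ and (B) contradicts (\ref{eqn:bad}). So $\kappa=ns<s'$ and $r=s'/n$.

Put $\delta=s'-ns\ge1$ and $c=na-b$. Then (A) gives $\delta<sc/b$, and (B) gives $na\le a+b$. Thus
\[
1\le c\le a,\qquad s\ge2 .
\]
Normalise $\xi,\eta$ and remove terms as in (\ref{txt:compose}). The term $x^n$ remains, and all remaining terms have $j\ge n$.

Let $u$ have weights $(1,1,n)$ in $t,x,y$. It is also monomial in $t,x,\eta$, and $\ini_u\eta=y-c_{0n}x^n$. As $u$ is elementary on $R$, some $\varphi^\flat$ has $u(\varphi^\flat)\le1+n$. Write
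\[
\ini_u\varphi^\flat=t^l\Psi(x,y)+(\text{terms of higher order in }t),\qquad\Psi\ne0 .
\]
The weight of $\Psi$ is $1+n-\varepsilon$ with $\varepsilon\ge l$. Let $\mu$ be the exponent of $\ini_u\eta$ in $\Psi$. Then
\begin{equation}\label{eqn:I}
n\mu\le1+n-\varepsilon .
\end{equation}
The monomial $t^lx^{1+n-\varepsilon-n\mu}\eta^\mu$ occurs in the expansion of $\varphi^\flat$ in $t,x,\eta$. Its $w$-value therefore exceeds $k$, which means
\begin{equation}\label{eqn:gain}
(\mu-1)\delta>s\varepsilon-l\ge(s-1)\varepsilon .
\end{equation}
Some monomial $x^my^p$ of $\Psi$ has $m\ge n\mu$. Applying (\ref{eqn:deg}) to $t^lx^my^p$, with $m+np=1+n-\varepsilon$, we get
\[
cn\mu\le c+(b+n)\varepsilon .
\]
Add $c(n-1)$ times (\ref{eqn:I}). This yields $cn(\mu-1)\le(a+1-c)\varepsilon\le a\varepsilon$. Consequently
\[
(\mu-1)\delta\le\frac{a\varepsilon}{cn}\cdot\frac{sc}{b}\le\frac{s\varepsilon}{2},
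\]
contrary to (\ref{eqn:gain}).
\end{proof}

\section{Local analysis in the tangential case}\label{sec:two}
Now let $w(t)\ge2$. We use the notation of the tangential case of (\ref{txt:cases}), so $\rho=s'/s$ and $T=1+\rho$. Put
\[
n=\ord(\eta|_\Gamma),\qquad j=\ord(\xi|_\Gamma).
\]
Suppose that $\tau$ is a uniformiser on $\Gamma$, that $j$ is finite and that $j\le n$. Then some $\eta_1=\eta-\varepsilon\tau^{n-j}\xi$, with $\varepsilon$ a unit, vanishes on $\Gamma$. If $n=\infty$ we take $\eta_1=\eta$.

\begin{Lemma}
$\Gamma$ is of type V.
\end{Lemma}

\begin{proof}
Suppose it is of type S1 or S2. By (A) we have $\kappa>T/2$. Hence $\kappa\le\rho$, and (A) gives $\rho>b/a$. Therefore
\[
T>\frac{a+b}a,\qquad\frac{(a+b)^2}{ab}<\frac{T^2}\rho,\qquad rd=\frac{\rho d}{2\kappa}<\frac{\rho(a+b)}{2T}.
\]
With these, (B) for $l=1$ gives
\[
T<1+\frac{T(a+b+1)}{2e(a+b)} .
\]
As $T>2$, we get $e=1$. Then $a+b-1<2a$, so $a=b=1$.

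Now (B) reads $r>\rho/3$, so $1<\kappa<3/2$. It follows that $\tau$ is a uniformiser on $\Gamma$, that $\kappa=\rho$, and that $n\ge3$ and $s\ge3$. Also $j\ge2$.

If $j\ge3$, then $\xi\in(t,\tau^3,\eta)$. The valuation with weights $(1,1/3,\rho)$ in $t,\tau,\eta$ is at least $w/s$ and has $r\le\rho/3$. This contradicts (B).

Let $j=2$. Let $u$ have weights $(s+1,1,s)$ in $\eta_1,\tau,\xi$. Then $u\ge\frac{s+1}{s'}w$, so $u(\fb)>\frac53(s+1)$. Apply (\ref{lem:two}) to $u$ with $z_0=\eta_1$ and $\gamma=t$. This is allowed because $u(t)\ge2$. By (\ref{lem:flag}), for some $l+m\le1$,
\[
u(\fb)\le2l+(s+1)m+(2+l-m)s/2\le2+3s/2 .
\]
The two bounds are incompatible.
\end{proof}

\begin{Lemma}
$\rho<1/2$.
\end{Lemma}

\begin{proof}
Suppose $\rho\ge1/2$. If $\kappa=1/2$, then $r=\rho$. Here (A) gives $\rho<(b-a)/2a$, and (B$'$) gives $b'<1+\rho a'$. Hence $a'+b'<2+1/a$. Then $b=a+1$ and $\rho<1/2$, a contradiction.

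So $\tau$ is a uniformiser on $\Gamma$ and $n\ge2$. If $\rho\ge1$, then $r\le\rho/2$, contrary to (B$'$). Thus $1/2<\rho<1$, $\kappa=\rho$ and $r=1/2$. Now (B$'$) gives $b'=1$, and (A) gives $e=1$ and $\rho>a/b$.

We have $b=a+1$, $\Gamma=(t=x=0)$, $2\le s'<s$ and $j\ge2$. We may take $\tau=y$. By (\ref{lem:flag}) with $\lambda=1$, there is a $\varphi^\flat$ with
\[
l+m\le1,\qquad p\le2-m .
\]

\emph{Case 1: $j\rho\ge2$.} The valuation with weights $(1,1,\rho/2)$ in $t,x,y$ is at least $w/s$. By (\ref{lem:two}), its value on $\varphi^\flat$ is at most $l+m+\rho\le T$. This is a contradiction.

In the remaining cases $j\le3$.

\emph{Case 2: $j\le n$.} The valuation $w$ is monomial in $\eta_1,y,\xi$. We have $t\in(\xi,y^j)+\eta_1\fm$, so $w(t)\ge j$. Lemma \ref{lem:two} with $z_0=\eta_1$ and $\gamma=t$ gives
\[
w(\fb)\le lj+ms'+(2-m)s/j\le\max\{j+2s/j,\ s'+s/j\}\le k ,
\]
a contradiction.

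\emph{Case 3: $j=3$, $n=2$ and $\rho<2/3$.} Then $(a,b)=(1,2)$, $s'\ge3$ and $s\ge5$. The number $\theta=(s'-2)/(s-3)$ lies in $[1/2,1]$. Let $u$ have weights $(3,2,1)$ in $t,x,y$. Up to scalars,
\[
\ini_u\xi=t-c_1xy-c_2y^3,\qquad\ini_u\eta=x-c_3y^2,\qquad c_2c_3\ne0 .
\]
The form $\Phi=\ini_u\varphi^\flat$ has weight at most $3l+2m+p\le5$.

Let $o$ be the common zero of $\ini_u\xi$ and $\ini_u\eta$ in the plane $y=1$. Give these two coordinates the weights $(s-3,s'-2)$. Since $w(\varphi^\flat)>k$, the order of $\Phi$ at $o$ exceeds $k-5$.

The curve defined by $L=t-(c_1+c_2/c_3)xy$ passes through $o$ and is transversal to $\ini_u\xi=0$. Write $\Phi=L^i\Phi'$ with $L\nmid\Phi'$. Let $\pi$ be the order at $o$ of $\Phi'$ on $L=0$. The second part of (\ref{lem:two}) gives
\begin{equation}\label{eqn:last}
i\theta+\pi>1+\theta .
\end{equation}

The weight $D$ of $\Phi'$ is at most $5-3i$. Give $t,x,y$ the degrees $-1,1,2$. Then $\deg\Phi\le3$ by (\ref{eqn:deg}), and $\deg L\ge-1$. So $\deg\Phi'\le3+i$. Hence each monomial $t^{\alpha}x^{\beta}y^{D-3\alpha-2\beta}$ of $\Phi'$ satisfies
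\[
(2D-3-i)/7\le\alpha+\beta\le D/2 .
\]
On $L=0$, $y=1$, this monomial becomes a multiple of $x^{\alpha+\beta}$. Since $x(o)\ne0$, the order $\pi$ is bounded by the range of these exponents. Therefore
\[
\pi\le\min\{D/2,\ (3D+6+2i)/14\}\le\min\{(5-3i)/2,\ (3-i)/2\}.
\]
The first bound contradicts (\ref{eqn:last}) when $i\ge1$, and the second when $i\le1$.
\end{proof}

It remains to treat $s>2s'$. Then $h=\xi|_E$ has order at least two. Let $\gamma,\zeta$ be parameters on $E$ at $q$ with $\Gamma=(\gamma=0)$.

\begin{Lemma}\label{lem:cone}
Let $u$ have weights $(\alpha,\beta)$ in $\gamma,\zeta$. Assume that $u(\tau|_E)\ge1$, $u(\eta|_E)\ge s'$, $\alpha\le s/2$ and $u(h)<s$. If $\ini_uh$ is not a scalar multiple of a power of $\gamma$, then $\alpha(a+b)>kd$.
\end{Lemma}

\begin{proof}
In this proof we do not divide by $N$. The equation $\psi$ of $NC$ is the restriction of an element of $w$-value $W>Nk$. So $\psi=\sum h^i\psi_i$ with $u(\psi_i)\ge W-is$.

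Let $\mu$ be the largest integer such that $(\ini_uh)^\mu$ divides $\ini_u\psi$. Then
\[
u(\psi)\ge u\Bigl(\sum_{i\le\mu}h^i\psi_i\Bigr)\ge W-\mu(s-u(h)),
\]
since otherwise $(\ini_uh)^{\mu+1}$ would divide $\ini_u\psi$.

Write $\ini_uh=\gamma^ih'$, where $h'$ contains a term $\zeta^m$ with $m\ge1$. Then $u(h)=i\alpha+m\beta$, and $i\ge1$ or $m\ge2$. The quotient $\psi/\gamma^{N\nu}$ has value at most $Np_0\beta$, and $h'^\mu$ divides its initial form. So $\mu m\le Np_0$. We obtain
\[
k<\nu\alpha+p_0(s-i\alpha)/m\le\nu\alpha+p_0(s-\alpha).
\]
Now apply (\ref{eqn:segment}) with $T'=k$.
\end{proof}

\begin{Lemma}
We have $b=a+1$, $e=1$ and $h\equiv c\gamma^2$ modulo $\fm^3$ with $c\ne0$.
\end{Lemma}

\begin{proof}
Suppose that the quadratic part of $h$ is not a multiple of $\gamma^2$. Then (\ref{lem:cone}) with $\alpha=\beta=s'$ gives $\rho>a/b$, so $b>2a$. Inequality (B$'$) with $r=1/2$ then gives $a'+b'<2+2/b$. Hence $b=a+1$, a contradiction. So $h\equiv c\gamma^2$.

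Put $r=\max\{\rho,1/3\}$. The valuation with weights $(1,1/2,r)$ in $t$ and lifts of $\gamma,\zeta$ is at least $w/s$. Its inequality (B$'$) gives $b'<1+\rho a'$ or $2b'<3+a'$. As $a'\le b'$ are coprime, either inequality forces $b'=1$. Then (A) with $\kappa=1/2$ gives $e=1$.

If $c=0$, the weights $(1,r,r)$ also define a valuation at least $w/s$. Then (A) gives $3r>1+\rho$, which is false.
\end{proof}

\begin{Text}\label{txt:normal}
Now $\Gamma=(t=x=0)$. Put $y_1=\eta$ if $n=1$, and $y_1=y$ otherwise. For $c_0\in R$, expand $(1-c_0y)t$ on the surface $\xi=0$ in the parameters $x,y_1$, up to order $s$. Without changing $w$, we may then assume
\[
\xi=(1-c_0y)t-\sum c_{im}x^iy_1^m ,
\]
where each $c_{im}$ is zero or a unit of $R$. The only term of order at most two in the sum is $c_{20}x^2$, and $c_{20}\ne0$. We choose $c_0$ so that $c_{21}=0$. Set
\[
\xi_0=(1-c_0y)t-\sum c_{i0}x^i .
\]
Every term of $\xi-\xi_0$ is then one of
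\begin{equation}\label{eqn:terms}
y_1^m\ (m\ge3),\qquad xy_1^m\ (m\ge2),\qquad\text{a multiple of $x^2y_1^2$ or $x^3y_1$}.
\end{equation}
\end{Text}

\begin{Lemma}\label{lem:upper}
Let $u$ have weights $(s,\alpha,\beta)$ in $\xi_0,x,y_1$, where $\alpha+\beta=k/2$ and $\beta\le2s'$. Then $u(\fb)\le k$.
\end{Lemma}

\begin{proof}
Give $t,x$ the weights $2,1$. Since $\mu_2\le2$, some $\varphi^\flat$ has a leading form $\Phi\in\Bbbk[y][t,x]$ of weight at most $2$. The leading form of $\xi_0$ is the irreducible polynomial $\Xi=(1-c_0y)t-c_{20}x^2$. Write $\Phi=\Xi^i\Phi'$ with $\Xi\nmid\Phi'$. The weight $D$ of $\Phi'$ is at most $2-2i$.

Give $t,x,y$ the degrees $-1,a,b$. Then $\deg\Phi\le2a+1$ by (\ref{eqn:deg}), and $\deg\Xi=2a$. So each monomial $t^lx^my^p$ of $\Phi'$ has $l\le1-i$ and $am+bp-l\le2a+1-2ai$. Since $b=a+1\le2a$, we get
\[
p+m/2\le2(1-i)+i/b .
\]
In the generators $\xi_0,x$, the coefficient of $\xi_0^ix^D$ in $\Phi$ is the value of $\Phi'$ at $t=c_{20}/(1-c_0y)$, $x=1$. It is nonzero. After clearing the denominator, which is a unit at $q$, it is a polynomial in $y$ of degree at most $2(1-i)+i/b$. By (\ref{lem:two}),
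\[
u(\fb)\le is+2(1-i)(\alpha+\beta)+i\beta/b\le k . \qedhere
\]
\end{proof}

\begin{Text}
We finish by choosing $(\alpha,\beta)$ in (\ref{lem:upper}) so that $u\ge w$. For this we need $u(\tau)\ge1$, $u(\eta)\ge s'$, and value at least $s$ for the terms (\ref{eqn:terms}) which occur. Note that $u(x^2y_1^2)=k$ always, and that the conclusion of (\ref{lem:cone}) implies that its first weight exceeds $k/3$.
\begin{enumerate}
\item If $s\ge5s'$, take $(\alpha,\beta)=((s-3s')/2,\,2s')$. Then $u(\fm)\ge s'$ and $u(x^3y_1)\ge s$. Let $m_0$ be the least of the numbers $m/2$ for the terms $y_1^m$ and $m$ for the terms $xy_1^m$, if there are any. We have $m_0s'\ge k/3$, since otherwise (\ref{lem:cone}) applies with weights $(m_0s',s')$ and gives a contradiction. Hence $u(y_1^m)\ge4k/3$ and $u(xy_1^m)\ge\alpha+2k/3\ge s$.
\item If $3s'\le s<5s'$, take $(\alpha,\beta)=(s',\,(s-s')/2)$. Then $u(\fm)\ge s'$, and $y_1^3$, $xy_1^2$, $x^3y_1$ have value at least $s$.
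\item If $s<3s'$ and $n=1$, take $(\alpha,\beta)=((s-s')/2,\,s')$. Then $u(\fm)\ge1$ and $u(\eta)=s'$. The same three monomials have value at least $s$.
\item If $s<3s'$ and $n\ge2$, take $(\alpha,\beta)=(s',\,(s-s')/2)$. Then $u(\fm)\ge1$, and $u(\eta)\ge s'$ because $\eta\in(t,x,y^2)$. The monomials $y^4$, $xy^2$, $x^3y$ have value at least $s$. The term $y^3$ does not occur. Indeed $s'\ge2$ here, so otherwise (\ref{lem:cone}) with weights $(s',2s'/3)$ would give $s'>k/3$.
\end{enumerate}
In every case $k<w(\fb)\le u(\fb)\le k$. This contradiction proves (\ref{thm:ineq}), and with it (\ref{thm:main}). \qed
\end{Text}

\section{Applications to classification and to thresholds}\label{sec:appl}
\begin{proof}[Proof of \textup{(\ref{thm:G})}]
Let $R'$ be the localisation of $R[Z_g\mid g\in G]$ at the prime generated by $\fm$. Let $G$ act on $R$ as given, and permute the variables by left translation. The action on the residue field of $R'$ is faithful. So $R'$ is finite \'etale over the excellent regular local ring $R'^G$.

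Put $Y'=Y\times_RR'$. Terminality is preserved by smooth base change and by \'etale descent. The components of $E$ remain irreducible on $Y'$. Hence $Y'/G\to\Spec R'^G$ is a divisorial contraction, and it is a weighted blowup by (\ref{thm:main}). Parameters of $R'^G$ are parameters of $R'$, so $Y'\to\Spec R'$ is a weighted blowup too. Thus $E$ is irreducible.
\end{proof}

\begin{proof}[Proof of \textup{(\ref{thm:dom})} for an ordinary double point]
After an \'etale extension, the exceptional divisor of the blowup $Y$ of $P$ is $E=\bP^1\times\bP^1$. The scheme $Y$ is regular and $k_E=1$. Let $N=v_P(\fa)$, which we may assume positive, and let $\fb$ be the weak transform of $\fa$. We must show $v(\fb)\le Nk_{v/Y}$.

An element of $\fa$ cuts out a divisor $NC$ on $E$, with $C$ of type $(1,1)$. So (\ref{lem:order}) settles the case where the centre of $v$ is a curve. Suppose that the inequality fails at a closed point $q$. Then (\ref{thm:ineq}) and (\ref{txt:cases}) give a monomial valuation on $E$ with $\bar v(C)>\sigma+\sigma'$. Let $\Gamma$ be the fibre through $q$ of one ruling. In (\ref{lem:two}) we have $\nu\le1$ and $p\le1$. So $\bar v(C)\le\kappa+r\le\sigma+\sigma'$, a contradiction.
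\end{proof}

A c$A_n$ point is reduced to a regular point by projection.

\begin{Proposition}\label{prp:cA}
Let $\Bbbk$ be algebraically closed, and let $X=\Spec\Bbbk[[x,y,z,t]]/(xy-g(z,t))$ with $g$ reduced of order $d\ge2$. Let $w$ be the valuation of a divisorial contraction to the closed point $P$. After a change of coordinates preserving the equation, $w$ is given by an elementary valuation of $A=\Bbbk[[y,z,t]]$.
\end{Proposition}

\begin{proof}
Let $V$ be the blowup of $I=(y,g)$ in $\Spec A$. Then $X$ is the completion of $V$ at its only singular point, with $x=g/y$. We have $k_{v/A}=k_{v/V}+v(I)$. The valuation $w_i$ with weights $(d-i,i,1,1)$, $0<i<d$, is elementary on $A$ and has discrepancy one over $X$. So we may assume $w\ne w_1$.

Take $\fa$ and $N$ as in (\ref{eqn:unique}). Then $w_1(\fa)<N$, so $\fa$ contains an element of order less than $N$. Consider the substitutions $z\mapsto z+\alpha x$, $t\mapsto t+\beta x$, with the change of $y$ which restores the equation. They preserve each $w_i$. Their $x$-axes sweep out a dense subset of a component of the tangent cone, and exchanging $x$ and $y$ reaches the other component if there is one. We may therefore assume that our element has order less than $N$ on the $x$-axis.

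By Weierstrass preparation, $\fa$ contains a distinguished polynomial in $x$ of degree $N$, and is generated by polynomials $\varphi(x)\in A[x]$ of degree at most $N$. Let $\fa'\subset A$ be generated by all the corresponding elements $y^N\varphi(g/y)$. Then $\fa'\cO_V$ equals $I^N\fa$ at $P$ and $I^N$ elsewhere. By (\ref{eqn:unique}), $v(\fa')\le Nk_{v/A}$ for every $v$ centred at the closed point of $A$, with equality only for $w$. Now apply (\ref{thm:ineq}).
\end{proof}

\begin{proof}[Proof of the third part of \textup{(\ref{thm:sing})}]
Keep the notation above. Let $w$ have weights $(1,s,s')$ in $\tau,\xi,\eta$, with $s\le s'$ coprime. The curve defined by $I$ has $d$ regular branches with distinct tangents.

On the weighted blowup of $\Spec A$, the weak transform of $\fa'$ has order at least $N$ along each branch. At a quotient point its order on the regular cover is less than $N$, by the strict inequality for the valuation in (\ref{txt:quot}). So the branches avoid the quotient points. As $s,s'$ are coprime and the branches are regular, $\xi$ and $\eta$ vanish on each branch to orders at least $s$ and $s'$. The tangents are distinct, so $s=1$.

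As $w\ne w_1$, we have $s'\ge2$. The restriction of $\eta$ to $y=0$ then has order at least $\min\{s',d\}\ge2$. Hence $z,t,\eta$ are parameters for $w$, and $w(y)\ge\min\{s',d\}$. On the other hand $w(y)<w(g)=d$. Thus $s'<d$ and $w=w_{s'}$.
\end{proof}

\begin{proof}[Proof of \textup{(\ref{thm:ct})}]
By (\ref{thm:ineq}), the infimum may be taken over elementary valuations $w$. Let $\fa$ be monomial in parameters $z_i$. The monomial valuation with weights $w(z_i)$ is elementary, has the same value on $\fa$, and has discrepancy at most $k_w$. So the threshold of $\fa$ depends only on its set of exponents.

For arbitrary $\fa$ and parameters $z$, let $\fa_z$ be the smallest monomial ideal in $z$ containing $\fa$. The threshold of $\fa$ is the infimum of those of the $\fa_z$. Choose a sequence of parameter systems approaching this infimum.

By Maclagan's theorem \cite{Ma01}, every infinite sequence of monomial ideals has a weakly descending subsequence. So we may assume that the sets of exponents descend. Their intersection is nonempty, since all the $\fa_z$ have the same order. Each positive weight vector eventually has the same minimum on these sets as on their intersection. Hence the intersection defines a monomial ideal with the same threshold as $\fa$. Maclagan's theorem also excludes a strictly increasing sequence of thresholds of monomial ideals.
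\end{proof}

\end{document}
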